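\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\Y}{\mathbb Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\diag}{\operatorname{diag}}

\title[Stability and non-uniqueness of asymmetric Burgers vortices]
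{Three-Dimensional Stability of Strongly Asymmetric Burgers Vortices:
Optimal Decay and the Failure of Uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A Burgers vortex is a steady Navier--Stokes flow maintained by a linear
strain, with two parameters: the asymmetry $\lambda\in[0,1)$ and the
circulation $\alpha\in\R$. For all $(\lambda,\alpha)$ outside a compact
subset of $(0,1)\times\R$, we construct a Burgers vortex that is
nonlinearly stable under three-dimensional perturbations, with the optimal
rate $(1-\lambda)/2$. Stable layers exist for
$|\alpha|\le c(1-\lambda)^{-1/2}$ and stable tubes for
$|\alpha|\ge C\log\frac2{1-\lambda}$, and both scales are sharp. For
$\lambda$ near $1$ the two ranges overlap. In the overlap there are at
least three Burgers vortices with the same circulation, and one of them is
not exponentially stable. The expected extension of the axisymmetric
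uniqueness and stability theory to all parameters is therefore false.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Intense vorticity in turbulent flows is organized in tubes and layers, in
which stretching by the surrounding flow compensates for diffusion.
Burgers \cite{Bu} found explicit steady models of both: a round tube in an
axisymmetric strain and a flat layer in a plane strain. Intermediate
strains are described by an asymmetry $\lambda\in[0,1)$. The corresponding
steady states of finite circulation $\alpha$ are the asymmetric Burgers
vortices.

These vortices were computed by Robinson and Saffman \cite{RS} and by
Prochazka and Pullin \cite{PP}. Moffatt, Kida and Ohkitani \cite{MKO}
derived their expansion for large $\alpha$ and argued that a strong vortex
survives for an exponentially long time even when $\lambda>1$. In a plane
strain, Neu \cite{Neu} and Lin and Corcos \cite{LC} found that a layer
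collapses into round vortices only above a critical strength. These two
formal observations are the physical basis of our construction.

In the rigorous planar theory, Gallay and Wayne proved that the
axisymmetric vortex attracts all integrable data with its circulation
\cite{GWglobal}. They constructed asymmetric vortices, stable in two
dimensions, for small $\lambda$ and all $\alpha$ \cite{GW}. Maekawa treated
large circulation for $\lambda<1/2$ \cite{M1} and then proved existence for
all parameters \cite{M2}. The stabilizing effect of rotation was
established in \cite{M3} and quantified by Li, Wei and Zhang \cite{LWZ}.
The survey of Gallay and Maekawa \cite[Section~1]{GMreview} records the
expectation that the existence, uniqueness and stability results of the
axisymmetric case all persist for asymmetric strains.

Three-dimensional stability was proved by Gallay and Wayne \cite{GWlow} for
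each $\lambda$ and small $\alpha$, and by Gallay and Maekawa \cite{GM3D}
for $\lambda=0$ and all $\alpha$. The work closest to ours is that of Jia
and Tao \cite{JT}. They obtain stability at the optimal rate
$(1-\lambda)/2$ for all $\alpha$ and all weights $m>3$, provided that
$\lambda$ is below a small absolute constant. They also report a
computer-assisted result of Salkimbayev \cite{Sal} on linear stability
beyond $\lambda=1/2$ at large circulation, which we know only through their
description.

We prove nonlinear stability at the optimal rate for every asymmetry, apart
from a compact set of parameters. We also show that the statement one would
hope for, namely a unique and stable vortex for every $(\lambda,\alpha)$,
is false.

Write $x\in\R^2$ for the horizontal variable, $x_3$ for the axial one, and
$r=|x|$. Set
\[
a_1=\frac{1+\lambda}2,\qquad a_2=\nu=\frac{1-\lambda}2,\qquad
A=\diag(a_1,a_2),\qquad M=\diag(-a_1,-a_2,1),
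\]
\[
L_\lambda=\Delta+Ax\cdot\nabla+1=L_0+\lambda\cM,\qquad
v^f(x)=\frac1{2\pi}\int\frac{(x-y)^\perp}{|x-y|^2}f(y)\,dy,
\]
where $\cM=\frac12(x_1\partial_1-x_2\partial_2)$. A \emph{Burgers vortex}
with parameters $(\lambda,\alpha)$ is a real Schwartz function $\omega$ on
$\R^2$ such that
\begin{equation}\label{eq:steady}
L_\lambda\omega=u\cdot\nabla\omega,\qquad u=v^\omega,\qquad
\int\omega\,dx=\alpha .
\end{equation}
For $\lambda=0$ the only one is $\alpha G$, where
$G=\frac1{4\pi}e^{-r^2/4}$ \cite{GWglobal}.

Let $L^2(m)$ and $H^k(m)$ be the spaces with weight
$\jx^{2m}=(1+r^2)^m$, where $m>1$. Let $\X(m)$ be the space of
$\eta\in BC(\R_{x_3};L^2(m))^3$ with $\int\eta_3\,dx=0$ for every $x_3$,
and let $\Y(m)$ be its divergence-free subspace. Put
$\overline\Omega=\omega e_3$ and $\overline U=(u,0)$. A perturbation $\eta$
of the vorticity, with three-dimensional Biot--Savart velocity $v$, solves
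\begin{equation}\label{eq:mild}
\eta(t)=T(t)\eta_0+\int_0^tT(t-s)\curl\bigl(\overline U\times\eta
+v\times\overline\Omega+v\times\eta\bigr)(s)\,ds .
\end{equation}
Here $T(t)$ is the evolution generated by
$\Delta-M(x,x_3)\cdot\nabla+M$ on $\R^3$. As in \cite{GM3D,JT}, a
\emph{mild solution} is a solution of \eqref{eq:mild} that is locally
bounded in time with values in $\Y(m)$, and is continuous in time for the
topology of locally uniform convergence in $x_3$.

\begin{theorem}[Stability outside a compact set of parameters]
\label{thm:main}
There are absolute constants $\lambda_*\in(0,\frac12]$ and $c_1,C_1,K>0$
such that the following holds for $\lambda\in[0,1)$ and $\alpha\in\R$.
\begin{enumerate}
\item[(i)] If $|\alpha|\le c_1(1-\lambda)^{-1/2}$, there is a Burgers
vortex $\omega^{\rm layer}$, constructed in Proposition~\ref{prop:layer},
with $\|\omega^{\rm layer}\|_2^2\le\alpha^2\sqrt{1-\lambda^2}/(2\pi)$.
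\item[(ii)] If $|\alpha|\ge C_1\log\frac2{1-\lambda}$, there is exactly one
Burgers vortex $\omega^{\rm tube}$ with
$\|\omega^{\rm tube}-\alpha G\|_{H^1(4)}\le K$.
\item[(iii)] If $\lambda\le\lambda_*$ and $|\alpha|\le C_1\log4$, there is
at least one Burgers vortex.
\end{enumerate}
Let $\omega$ be the vortex in \textup{(i)}, the vortex in \textup{(ii)}, or
any vortex in \textup{(iii)}, and let
\[
m>m_\lambda:=\frac{2-\lambda}{1-\lambda}.
\]
Then there are $C,\delta>0$, depending on $\omega$, $\lambda$ and $m$, such
that each $\eta_0\in\Y(m)$ with $\|\eta_0\|_{\X(m)}\le\delta$ generates a
unique global mild solution, and
\begin{equation}\label{eq:decay}
\|\eta(t)\|_{\X(m)}\le Ce^{-\nu t}\|\eta_0\|_{\X(m)},\qquad t\ge0 .
\end{equation}
This statement is false with any exponent larger than $\nu$, and it is
false for $1<m<m_\lambda$.
\end{theorem}

\begin{remark}
Cases (ii) and (iii) cover every $\alpha$ when $\lambda\le\lambda_*$. This
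is the regime of \cite{JT}, and there $m>3$ is replaced by $m>m_\lambda$,
with $m_0=2$. Cases (i) and (ii) cover every $\alpha$ when $\lambda$ is
close to $1$. The parameters that remain lie in a compact subset of
$(0,1)\times\R$.
\end{remark}

\begin{theorem}[Failure of uniqueness and of universal stability]
\label{thm:three}
There is $\lambda^*<1$ such that, for $\lambda\in[\lambda^*,1)$, the range
\begin{equation}\label{eq:overlap}
C_1\log\frac2{1-\lambda}\le|\alpha|\le\frac{c_1}{\sqrt{1-\lambda}}
\end{equation}
is nonempty, and in this range there are at least three Burgers vortices
with parameters $(\lambda,\alpha)$. Two of them are the stable vortices
$\omega^{\rm layer}$ and $\omega^{\rm tube}$. The planar linearization at
the third has a real eigenvalue $z\ge0$ with a Schwartz eigenfunction of
zero mass. For the third vortex, no estimate
$\|\eta(t)\|_{\X(m)}\le\phi(t)\|\eta_0\|_{\X(m)}$ with $\phi(t)\to0$ holds
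for all small data.

Moreover, there is no continuous map $[0,1)\times\R\to L^2(\R^2)$ that
assigns to each $(\lambda,\alpha)$ a Burgers vortex with these parameters.
\end{theorem}

\begin{proposition}[Sharpness of the two scales]\label{prop:scales}
Every Burgers vortex satisfies
\begin{equation}\label{eq:enstrophy}
\Bigl|\|\omega\|_2^2-\frac{\alpha^2}{8\pi}\Bigr|
\le\frac{\lambda|\alpha|}{\sqrt{1-\lambda^2}} .
\end{equation}
In particular, $\|\omega\|_2^2\le\alpha^2/(16\pi)$ forces
$|\alpha|\le16\pi(1-\lambda)^{-1/2}$. If $|\alpha|\ge1$ and
$\|\omega-\alpha G\|_{H^1(4)}\le K'$ for some $K'$, then
$|\alpha|\ge c(K')\log\frac1{1-\lambda}$ with $c(K')>0$.
\end{proposition}

\begin{remark}
We do not decide whether a stable vortex exists for every parameter in the
remaining compact set. We also do not prove that the eigenvalue in
Theorem~\ref{thm:three} is strictly positive, and we do not treat
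$m=m_\lambda$.
\end{remark}

The proof consists of four steps.

\medskip\noindent\textbf{Step 1: Layers.}
As $\lambda\to1$, the modes of $L_\lambda$ that relax slowly are those with
a fixed profile in $x_1$. To leading order, the Biot--Savart interaction
does not force these modes. This cancellation allows a contraction argument
up to $|\alpha|\sim\nu^{-1/2}$.

\medskip\noindent\textbf{Step 2: Tubes.}
The weight $G^{-1}$ cannot be used on the whole plane when
$\lambda\ge1/2$. We build a Lyapunov function in the sense of Khasminskii
\cite{Kh}, which reaches the size $e^{c|\alpha|}$ at
$r\sim|\alpha|^{1/2}$ and so pays for negative powers of $\nu$. It confines
vortices and eigenfunctions to $r\le\log|\alpha|$. On that disc the
asymmetry is controlled by the resolvent bound of \cite{LWZ}.

\medskip\noindent\textbf{Step 3: Three-dimensional stability.}
Planar spectral stability implies \eqref{eq:decay} for every
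$(\lambda,\alpha)$. The damping of axial derivatives is the idea of
\cite{GM3D}. The splitting of the operator, the first-moment decomposition
and the location of the horizontal eigenvalues follow \cite{JT}. We give
proofs because the hypotheses of \cite{JT} do not hold here.

\medskip\noindent\textbf{Step 4: Multiplicity.}
The Leray--Schauder degree of \eqref{eq:steady} is one, and each stable
vortex has index one. Two stable vortices therefore force a third vortex.

\medskip\noindent\textbf{Organization of the paper.}
Section~\ref{sec:prelim} contains the spectral and topological
preliminaries. Section~\ref{sec:planar} constructs the vortices and proves
their planar stability. Section~\ref{sec:3D} treats three-dimensional
perturbations, and Section~\ref{sec:sharp} proves the sharpness and
multiplicity statements.

\section{The weighted semigroups and the set of stationary profiles}
\label{sec:prelim}

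This section reduces planar decay to an eigenvalue condition and computes
the degree of the stationary problem.

\subsection{The linearized operators}
For a Burgers vortex $\omega$, define
\begin{gather*}
P=L_\lambda-u\cdot\nabla,\qquad P^*=\Delta+(u-Ax)\cdot\nabla,\\
\cA f=Pf-v^f\cdot\nabla\omega,\qquad
\cH h=(P-1-A)h+(h\cdot\nabla)u ,
\end{gather*}
where $f$ is scalar and $h$ has two components. We repeatedly use
\begin{equation}\label{eq:BS2}
\|v^f\|_\infty\le C(\|f\|_1+\|f\|_4),\qquad\int(v^fg+v^gf)\,dx=0 ,
\end{equation}
the second identity being due to the oddness of the kernel. It gives
$\int x_j\omega=0$ and
\begin{equation}\label{eq:moments}
\int\cA f=0,\qquad\int x_j\cA f=-a_j\int x_jf,\qquad j=1,2 .
\end{equation}
A subscript $0$ on a function space denotes zero mass, and a subscript $00$
denotes zero mass and zero first moments. Our planar stability condition is
\begin{equation}\tag{S}\label{S}
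\cA\text{ has no eigenfunction in }\mathcal S_{00}(\R^2)
\text{ with eigenvalue }\Rea z\ge-\nu .
\end{equation}

\begin{lemma}[Consequences of Kato's inequality]\label{lem:kato}
\textup{(a)} If $f$ is Schwartz and $(z-P)f=h$, then
$P|f|\ge\Rea z\,|f|-|h|$ in distributions. If $h=0$ and $f\ne0$, then
$\Rea z\le0$.

\textup{(b)} Let $\varphi\ge0$ be Lipschitz and rapidly decreasing, with
$P\varphi\ge0$. Then $\varphi>0$ everywhere or $\varphi\equiv0$. In
particular, a real Schwartz solution of $Pf=zf$ with $z\ge0$ does not
change sign.
\end{lemma}

\begin{proof}
The inequality in (a) is Kato's. Since $P$ is in divergence form, testing
with cutoffs tending to $1$ gives the rest of (a). The same test shows that
the nonnegative measure $P\varphi$ in (b) vanishes. The strong maximum
principle then applies. For the last claim take $\varphi=f_+$.
\end{proof}

We have $e^{tL_\lambda}f=e^t(k_t*f)(e^{tA}x)$ with a Gaussian probability
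density $k_t$. For $t\le1$ this operator maps $L^2(m)$ to $H^k(m)$ with
norm $O(t^{-k/2})$. Its generator has the maximal distributional domain,
which lies in $H^1(m)$. Integration by parts gives
\[
\Rea\langle L_\lambda f,f\rangle_{L^2(m)}=-\|\nabla f\|_{L^2(m)}^2
+\int\Bigl(\frac12-m\frac{Ax\cdot x}{\jx^2}+O(\jx^{-2})\Bigr)
|f|^2\jx^{2m}.
\]
Put $\beta_m=\frac12-m\nu$, so that $\beta_m<-\nu$ exactly when
$m>m_\lambda$. For each $\sigma<-\beta_m$ there is $0\le q\in C_c^\infty$
such that
\begin{equation}\label{eq:absorb}
\Rea\langle(q-L_\lambda)f,f\rangle_{L^2(m)}
\ge\|\nabla f\|_{L^2(m)}^2+\sigma\|f\|_{L^2(m)}^2 .
\end{equation}
The same $q$ can be used for all smaller $\lambda$, and for both $m$ and
$m+1$.

\begin{lemma}[Essential spectrum]\label{lem:ess}
On $L^2(m)$ the operator $e^{t\cA}-e^{tL_\lambda}$ is compact. The
essential growth bounds of $\cA$ and $\cH$ are at most $\beta_m$ and
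$\beta_m-1$. Every eigenfunction whose eigenvalue lies to the right of the
respective bound is Schwartz.
\end{lemma}

\begin{proof}
The operators $q$, $\cA-L_\lambda$ and $\cH-(L_\lambda-1-A)$ are bounded
from $H^1(m)$ to $L^2(m)$. They are compact from $H^2(m)$ to $L^2(m)$,
since $u$ and $\nabla u$ vanish at infinity and $\omega$ is Schwartz. By
Duhamel's formula and smoothing, each of them changes the semigroup by a
compact operator. Comparison with $L_\lambda-q$ and \eqref{eq:absorb} gives
the two bounds.

By \cite[Corollary~IV.2.11]{EN}, a closed half-plane to the right of the
essential growth bound contains finitely many spectral points, each with a
spectral projection of finite rank. For $m'>m$, such a projection agrees on
the dense subspace $L^2(m')$ with the corresponding projection of that
space. Its finite-dimensional range is therefore contained in $L^2(m')$.
Thus eigenfunctions lie in every $H^1(m')$, and elliptic regularity makes
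them Schwartz.
\end{proof}

\begin{proposition}[Planar decay]\label{prop:planar}
Let $m>m_\lambda$. Then $\|e^{t\cH}\|\le Ce^{-t/2}$ on $L^2(m)^2$. If
\eqref{S} holds, then $\|e^{t\cA}\|\le Ce^{-\nu t}$ on $L^2_0(m)$.
\end{proposition}

\begin{proof}
The growth bound is the maximum of the essential growth bound and the
spectral bound \cite[Corollary~IV.2.11]{EN}. For $\cH$ we argue as in
\cite[Section~3.1]{JT}, using
\[
\diver\cH h=(P-1)\diver h,\qquad\cH\nabla^\perp\psi=\nabla^\perp(P-2)\psi .
\]
Suppose that $\cH h=zh$ with $\Rea z>-1$. Then $h$ is Schwartz, and
Lemma~\ref{lem:kato}(a) gives $\diver h=0$. Hence $h=\nabla^\perp\psi$ with
$\psi$ Schwartz, and the same lemma gives $\psi=0$. So the growth bound of
$\cH$ is at most $-1$.

By \eqref{eq:moments} the space $L^2_{00}(m)$ is invariant under
$e^{t\cA}$, and by \eqref{S} the growth bound there is less than $-\nu$.
Differentiating \eqref{eq:steady} gives
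$\cA\partial_j\omega=-a_j\partial_j\omega$. If $\alpha\ne0$, these two
eigenfunctions span a complement of $L^2_{00}(m)$ in $L^2_0(m)$. If
$\alpha=0$, then $\omega=0$ by Lemma~\ref{lem:kato}(b), and we use the
eigenfunctions $\partial_je^{-Ax\cdot x/2}$ instead.
\end{proof}

\subsection{Compactness and degree}
Fix $\lambda_1<1$ and $m\ge4$ with $m>m_{\lambda_1}$. Let $Z$ be the real
space $H^1(m)$, and choose $q$ in \eqref{eq:absorb} with $\sigma>0$. For
$\lambda\le\lambda_1$, define
\[
\cT_{\lambda,\alpha}(\omega)=(q-L_\lambda)^{-1}
\Bigl(q\omega-v^\omega\cdot\nabla\omega
+\Bigl(\alpha-\int\omega\Bigr)G\Bigr).
\]
Call a vortex \emph{regular} if $\cA$ has no eigenfunction of zero mass
with eigenvalue in $[0,\infty)$. By \eqref{eq:moments}, condition \eqref{S}
implies regularity.

\begin{lemma}[Degree of the stationary problem]\label{lem:degree}
The fixed points of $\cT_{\lambda,\alpha}$ in $Z$ are exactly the Burgers
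vortices. Those with $\lambda\le\lambda_1$ and $|\alpha|\le\alpha_1$ form a
compact subset of $Z$. The degree of $I-\cT_{\lambda,\alpha}$ on large
balls is $1$. A regular vortex has index $1$, and it continues in a locally
unique and continuous way as $(\lambda,\alpha)$ varies.
\end{lemma}

\begin{proof}
Since $|v^\omega|\le C\jx^{-1}\|\omega\|_Z$, the bracket in the definition
of $\cT$ lies in $L^2(m+1)$. The operator $(q-L_\lambda)^{-1}$ maps this
space into $H^1(m+1)\cap H^2_{\rm loc}$, hence compactly into $Z$. As a map
into $Z$ it is Lipschitz in $\lambda$, by the resolvent identity. So $\cT$
is compact, and $\cT$ and $D_\omega\cT$ are continuous in all variables.

Integrating the fixed-point equation gives $\int\omega=\alpha$, and then
\eqref{eq:steady}. The gain of one weight can be repeated with suitable
$q$, so $\omega$ is Schwartz. Lemma~\ref{lem:kato}(b) gives
$\|\omega\|_1=|\alpha|$. The identity
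$\|\nabla\omega\|_2^2=\frac12\|\omega\|_2^2$ and Nash's inequality give
$\|\omega\|_{H^1}+\|u\|_\infty\le C|\alpha|$. By \eqref{eq:absorb},
\[
\|\omega\|_Z^2\le C\|\omega\|_2^2+C|\alpha|\int\omega^2\jx^{2m-1}.
\]
Splitting the last integral at a large radius bounds $\|\omega\|_Z$, and
compactness follows.

For $s\ge0$ put $\ell(f)=\int f$ and
\[
\mathcal C_s=(q+s-L_\lambda)^{-1}(q+\cA-L_\lambda-G\ell).
\]
These operators are compact on $Z$, with $\mathcal C_0=D_\omega\cT$ and
$\|\mathcal C_s\|\le Cs^{-1/2}$. If $\mathcal C_sf=f$, then
$(s-\cA)f+\ell(f)G=0$. Integration gives $\ell(f)=0$, so $\cA f=sf$. For a
regular vortex, $I-\mathcal C_s$ is therefore invertible for all $s\ge0$.
This gives index $1$, and the implicit function theorem gives the
continuation. At $\alpha=0$ the only vortex is $0$, which is regular by
Lemma~\ref{lem:kato}(b). Homotopy in $\alpha$ gives degree $1$.
\end{proof}

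\section{The construction and spectral stability of layers and tubes}
\label{sec:planar}

This section proves the existence statements of Theorem~\ref{thm:main} and
verifies \eqref{S} in each case. The reflection
$\omega\mapsto-\omega(-x_1,x_2)$ reverses $\alpha$ and preserves \eqref{S},
so we may assume $\alpha\ge0$.

\subsection{The layer branch}
Use the variables $s=\sqrt{a_1}\,x_1$ and $y=\sqrt\nu\,x_2$. Let
$\varphi_0(s)=(2\pi)^{-1/2}e^{-s^2/2}$, and define $\varphi_j$ by
$\varphi_j'=-\sqrt{j+1}\,\varphi_{j+1}$. The functions
$e_{jk}=\varphi_j(s)\varphi_k(y)$ form an orthonormal basis of
$\cF=L^2(e_{00}^{-1}ds\,dy)$, and
\[
L_\lambda e_{jk}=-\mu_{jk}e_{jk},\qquad\mu_{jk}=a_1j+\nu k .
\]
Write $f_{jk}$ for the coefficients of $f$. Let $\cF^1$ be the space with
norm
\[
\|f\|_{\cF^1}^2=\|\partial_sf\|_\cF^2+\|\partial_yf\|_\cF^2
=\sum(j+k+2)|f_{jk}|^2 .
\]
Set $\cB(f,h)=\diver J$, where $J=v^fh+v^hf$. By \eqref{eq:BS2}, the
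coefficients $\cB_{jk}$ vanish for $j+k\le1$. Below, $(z-L_\lambda)^{-1}$
acts on the modes $j+k\ge2$.

\begin{lemma}[Uniform bilinear estimate]\label{lem:bilinear}
There is an absolute constant $C_0$ such that, for all $\lambda\in[0,1)$
and $\Rea z\ge-\nu$,
\[
\|(z-L_\lambda)^{-1}\cB(f,h)\|_{\cF^1}
\le C_0\|f\|_{\cF^1}\|h\|_{\cF^1}.
\]
\end{lemma}

\begin{proof}
Normalize $\|f\|_{\cF^1}=\|h\|_{\cF^1}=1$. After a Fourier transform in
$y$, the Biot--Savart law reads
\[
\widehat{v^f}(s,\xi)=\frac1{2\sqrt{a_1}}\int
\bigl(i\sgn\xi,\ \sgn(s-s')\bigr)
e^{-\sqrt{\nu/a_1}\,|\xi||s-s'|}\widehat f(s',\xi)\,ds' .
\]
Let $\tilde v^f=(2\sqrt{a_1})^{-1}\int\sgn(s-s')f(s',y)\,ds'$. Since
$a_1\ge\frac12$ and $|e^{-t}-1|\le t$ for $t\ge0$, Plancherel's theorem
gives
\[
\|v^f(s,\cdot)\|_{H^1_y}\le C,\qquad
\|(v^f_2-\tilde v^f)(s,\cdot)\|_{L^2_y}\le C\sqrt\nu\,(1+|s|).
\]
Put $h^*(s)=\sup_y|h(s,y)|\varphi_0(y)^{-1/2}$. The one-dimensional Sobolev
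inequality gives $\int(h^*)^2\varphi_0^{-1}ds\le C$. The same bounds hold
with $f$ and $h$ exchanged. Therefore
\begin{equation}\label{eq:J1}
\sum(k+1)|J_{jk}|^2=\|\partial_yJ\|_\cF^2\le C .
\end{equation}
Since $\sgn$ is odd, $\int(\tilde v^fh+\tilde v^hf)\,ds=0$ for each $y$.
Hence
\begin{equation}\label{eq:J2}
\sum_k|(J_2)_{0k}|^2=\int\Bigl|\int J_2\,ds\Bigr|^2\frac{dy}{\varphi_0(y)}
\le C\nu .
\end{equation}

Now $\cB_{jk}=-\sqrt{a_1j}\,(J_1)_{j-1,k}-\sqrt{\nu k}\,(J_2)_{j,k-1}$. For
$j+k\ge2$ we have $\mu_{jk}\ge2\nu$, so $|z+\mu_{jk}|\ge\mu_{jk}/2$. If
$j\ge1$, then $\mu_{jk}\ge j/2$ and
\[
(j+k+2)\frac{|\cB_{jk}|^2}{\mu_{jk}^2}
\le2(k+3)\bigl(|(J_1)_{j-1,k}|^2+|(J_2)_{j,k-1}|^2\bigr).
\]
These terms are summed by \eqref{eq:J1}. If $j=0$, the left side is at most
$2\nu^{-1}|(J_2)_{0,k-1}|^2$, and these terms are summed by \eqref{eq:J2}.
\end{proof}

\begin{proposition}[Layers]\label{prop:layer}
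Let $c_1=1/(4C_0)$ and $|\alpha|\le c_1(1-\lambda)^{-1/2}$. There is a
Burgers vortex, continuous in $\alpha$ with values in $\cF^1$, that
satisfies \eqref{S} and the bound in Theorem~\ref{thm:main}\textup{(i)}.
\end{proposition}

\begin{proof}
Put $d=\alpha\sqrt{a_1a_2}$, so that $C_0|d|\le1/4$. By
Lemma~\ref{lem:bilinear}, the map
\[
\omega\mapsto de_{00}+\tfrac12L_\lambda^{-1}\cB(\omega,\omega)
\]
preserves the ball $\|\omega\|_{\cF^1}\le2|d|$ and is a $\frac12$-contraction
there. Its fixed point depends continuously on $\alpha$, solves
\eqref{eq:steady}, and is Schwartz by Lemma~\ref{lem:degree}. Also
\[
\|\omega\|_2^2\le\frac{\|\omega\|_\cF^2}{2\pi\sqrt{a_1a_2}}
\le\frac{\alpha^2\sqrt{1-\lambda^2}}{2\pi}.
\]

Let $\Rea z\ge-\nu$, and let $h$ be a finite combination of modes with
$j+k\ge2$. The equation $f=(z-L_\lambda)^{-1}(h-\cB(\omega,f))$ is solvable
in $\cF^1$ by a Neumann series, and then $(z-\cA)f=h$. So $z-\cA$ has dense
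range in $L^2_{00}(m)$. For $m>m_\lambda$, it is Fredholm of index zero by
Lemma~\ref{lem:ess}. It is therefore injective.
\end{proof}

\subsection{A Lyapunov function for tubes}\label{sec:lyap}
In this subsection and the next, $K\ge1$ is arbitrary and $\omega$ is a
vortex with
\begin{equation}\label{eq:HK}
\|w\|_{H^1(4)}\le K,\quad w=\omega-\alpha G,\qquad
\alpha\ge\alpha_0(K),\qquad\nu\ge e^{-c_*\alpha}.
\end{equation}
The absolute constant $c_*$ is fixed in Lemma~\ref{lem:lyap}, and
$\alpha_0(K)$ is increased as needed. Constants $C_K$ may depend on $K$,
while $c$ and $C$ are absolute. Put $\gamma=\alpha/(2\pi)$, so that
$\alpha v^G=\gamma(1-e^{-r^2/4})x^\perp/r^2$.

The function $w$ has zero mass and zero first moments. In complex notation,
\[
\frac1{x-y}=\frac1x+\frac y{x^2}+\frac{y^2}{x^3}+\frac{y^3}{x^3(x-y)}.
\]
Since $|y|^2w\in L^1$ and $|y|^3w\in L^{3/2}\cap L^4$, we obtain
\begin{equation}\label{eq:vw}
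|v^w(x)|\le CK\jx^{-3}.
\end{equation}
This estimate uses only the first condition in \eqref{eq:HK}.

We shall fix absolute constants $\Gamma\ge1$, large, and then
$\eps\le1/100$, small. Set $N=\eps\gamma$ and
\[
\tau=\frac N{N+r^2},\qquad\Phi=r^2+\eps\lambda(1-\tau)x_1x_2,\qquad
\Theta=\Bigl(1+\frac{\min(\Phi,2\Gamma\gamma)}N\Bigr)^N .
\]
Then $|\Phi-r^2|\le\eps r^2/2$, $|\nabla\Phi-2x|\le C\eps r$ and
$|\Delta\Phi|\le C$. Also $\Theta\ge e^{c\min(r^2,\gamma)}$ and
$|\nabla\log\Theta|\le Cr$.

\begin{lemma}[Weighted $L^1$ estimate]\label{lem:lyap}
There is $c_*>0$ such that the following holds under \eqref{eq:HK}. Let
$\frac16\le\kappa\le\frac15$ and $3\le p\le20$. If $f$ is Schwartz and
$(z-P)f=h$ with $\Rea z\ge-\nu$, then
\begin{equation}\label{eq:L1}
\int\jx^p\Theta^{\kappa-0.01}|f|
\le C_K\|f\|_1+C\int\jx^p\Theta^\kappa|h| .
\end{equation}
\end{lemma}

\begin{proof}
We construct a locally Lipschitz function $V$ such that
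\begin{equation}\label{eq:V}
0<V\le C\jx^p\Theta^\kappa,\qquad
(P^*+\nu)V\le C_K-c\jx^p\Theta^{\kappa-0.01}
\end{equation}
in distributions, with $\nabla V$ of polynomial growth. Testing the
inequality $(P+\nu)|f|\ge-|h|$ of Lemma~\ref{lem:kato} against $V$ then
gives \eqref{eq:L1}.

\medskip\noindent\textit{1. The outer region $r^2\ge\Gamma\gamma$.}
We claim that there is a smooth $\Psi$ on this region with
\begin{equation}\label{eq:Psi}
1\le\Psi\le3r^p,\qquad(P^*+\nu)\Psi\le-\nu^{p+1}r^p .
\end{equation}
Since $Ax\cdot x\ge\nu r^2$ and $x\cdot v^G=0$,
\begin{equation}\label{eq:rp}
(P^*+\nu)r^p\le-\nu r^p+C_Kr^{p-2}\one_{\{\nu r^2\le C_K\}} .
\end{equation}
If $\nu>1/8$, the last term vanishes for large $\alpha$, and we take
$\Psi=r^p$.

Let $\nu\le1/8$, so that $\lambda\ge3/4$ and $\lambda-2\nu\ge1/2$. By
\eqref{eq:vw}, the drift of $P^*$ differs by at most $C_Kr^{-3}$ from the
drift of
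\[
\mathcal G=\Delta-\nu x\cdot\nabla-\lambda x_1\partial_1
+\gamma r^{-2}\partial_\theta .
\]
For $n=(x_1^4+x_2^4)^{1/4}$ and $\zeta=x_1x_2/r^3$, a computation gives
\begin{align*}
(\mathcal G+\nu)n&=\frac{3x_1^2x_2^2r^2}{n^7}-\frac{\lambda x_1^4}{n^3}
+\gamma\zeta\,\frac{r(x_2^2-x_1^2)}{n^3},\\
(\mathcal G+\nu)\zeta&=-(\lambda-2\nu)\zeta
+\frac{3(\lambda x_1^2-1)\zeta}{r^2}-\frac\gamma{r^3}
+\frac{2\gamma x_1^2}{r^5}.
\end{align*}
Note that $r(x_2^2-x_1^2)/n^3=1+O(x_1^2/r^2)$. The terms $\gamma\zeta$
therefore cancel for $\varrho=n+\gamma\zeta/(\lambda-2\nu)$, and
\[
r^3(\mathcal G+\nu)\varrho\le-\tfrac34x_1^4-\gamma^2
+C\Bigl(x_1^2+\gamma+\frac{\gamma|x_1|^3}r+\frac{\gamma^2x_1^2}{r^2}\Bigr).
\]
For $r^2\ge\Gamma\gamma$ the bracket is at most
$C(\gamma^{-1}+\Gamma^{-1/2})(x_1^4+\gamma^2)$. Fix $\Gamma$ so large that,
for large $\gamma$, the right side is at most $-\gamma^2/2$, and
$r/2\le\varrho\le2r$. Since $|\nabla\varrho|\le C$, we get
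\[
(P^*+\nu)\varrho\le-\gamma^2/(4r^3).
\]
Take $\Psi=\varrho+\nu^pr^p$. After multiplication by $\nu^p$, the last
term of \eqref{eq:rp} is at most $C_K\nu^{(p-1)/2}r^{-3}$. It is absorbed
by $-\gamma^2/(4r^3)$, and \eqref{eq:Psi} follows.

\medskip\noindent\textit{2. The inner region $r^2\le3\Gamma\gamma$.}
The definition of $\Phi$ gives
\begin{gather*}
\alpha v^G\cdot\nabla\Phi=\lambda\tau(1-e^{-r^2/4})(x_1^2-x_2^2),\\
-Ax\cdot\nabla\Phi\le-r^2-\lambda(x_1^2-x_2^2)+2\eps|x_1x_2| .
\end{gather*}
Adding these and using \eqref{eq:vw}, we find
\[
P^*\Phi\le C_K-x_1^2-\tau x_2^2+2\eps|x_1x_2| .
\]
In this region $\tau\ge\eps/(4\Gamma)$, so
$2\eps|x_1x_2|\le2\sqrt{\Gamma\eps}\,(x_1^2+\tau x_2^2)$. Fix $\eps$ so
small that
\[
P^*\Phi\le C_K-\tfrac9{10}\tau r^2,\qquad
\frac N{N+\Phi}|\nabla\Phi|^2\le\tfrac{17}4\tau r^2 .
\]
Let $U=(1+\Phi/N)^{\kappa N}$. Its logarithm is concave in $\Phi$, and
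$\kappa\le1/5$. Thus
\[
P^*U\le\frac{\kappa N}{N+\Phi}\Bigl(C_K-\frac{\tau r^2}{20}\Bigr)U .
\]
Both $\tau$ and $N/(N+\Phi)$ are bounded below by absolute constants, and
$U\le e^\Phi$. Hence $(P^*+\nu)U\le C_K-U$.

\medskip\noindent\textit{3. Gluing.}
Let $D=(1+2\Gamma/\eps)^{\kappa N}=\max\Theta^\kappa$. On
$r^2=\Gamma\gamma$ we have $U\le e^{-c\gamma}D<D\Psi$. On
$r^2=3\Gamma\gamma$ we have $U\ge e^{c\gamma}D>D\Psi$ for large $\gamma$.
Define $V=U$ inside the first circle, $V=\min(U,D\Psi)$ between the
circles, and $V=D\Psi$ outside the second. The upper bound in \eqref{eq:V}
follows by separating the cases $\Phi\le2\Gamma\gamma$ and
$\Phi>2\Gamma\gamma$.

In the inner region, $U\ge\Theta^\kappa\ge c\jx^p\Theta^{\kappa-0.01}$. In
the outer region, $\Theta^{0.01}\ge e^{c\gamma}\ge\nu^{-21}$ if $c_*$ is a
sufficiently small absolute constant. Consequently
$D\nu^{p+1}r^p\ge r^p\Theta^{\kappa-0.01}$ there. So both $U$ and $D\Psi$
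satisfy the differential inequality in \eqref{eq:V} on their regions. A
minimum of supersolutions is a supersolution, which proves \eqref{eq:V}.
\end{proof}

From now on $R=\log\alpha$. We write $O(\alpha^{-\infty})$ for quantities
bounded by $C_{K,k}\alpha^{-k}$ for every $k$. Let $Y=L^2(G^{-1}dx)$.

\begin{lemma}[Localization]\label{lem:local}
Assume \eqref{eq:HK}. For $r\ge R-1$,
\[
|\omega|+|\nabla\omega|\le e^{-R^2/6}\jx^{-12}.
\]
Let $f$ be Schwartz, with $\cA f=zf$, $\Rea z\ge-\nu$ and
$\|f\|_1+\|f\|_4=1$. Then $|f|\le e^{-R^2/6}\jx^{-12}$ for $r\ge R-1$, and
\[
\|\one_{\{R\le r\le R+1\}}(|f|+|\nabla f|)\|_Y=O(\alpha^{-\infty}).
\]
\end{lemma}

\begin{proof}
Apply \eqref{eq:L1} to $\omega$, with $z=0$, $h=0$, $\kappa=1/5$ and
$p=20$. It gives $\int\jx^{20}\Theta^{0.19}|\omega|\le C_K\alpha$. On the
ball with centre $x$ and radius $\rho=(\alpha+|x|)^{-1}$, the drift of $P$
is $O(\rho^{-1})$ and the weights vary by a bounded factor. Rescaled
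interior estimates give
\[
|\omega|+|\nabla\omega|\le C_K\alpha^4\jx^{-17}\Theta^{-0.19}.
\]
Next, $(z-P)f=h$ with $h=-v^f\cdot\nabla\omega$ and
$\|v^f\|_\infty\le C$. Estimate \eqref{eq:L1} with $\kappa=0.19$ and $p=14$
gives $\int\jx^{14}\Theta^{0.18}|f|\le C_K\alpha^4$. By
Lemma~\ref{lem:kato}, $(P+\nu)|f|\ge-|h|$. The local maximum principle for
subsolutions \cite[Section~8.6]{GT}, on the same balls, yields
\[
|f|\le C_K\alpha^6\jx^{-12}\Theta^{-0.18}.
\]
For $r\ge R-1$ and large $\alpha$ we have $\Theta\ge e^{0.98R^2}$. Since
$0.18\cdot0.98>1/6$, the pointwise bounds follow.

Caccioppoli's inequality, which uses only $\Rea z\ge-\frac12$, bounds
$\nabla f$ in $L^2$ of the annulus by $C_K\alpha e^{-R^2/6}$. On the
annulus $G^{-1/2}\le Ce^{(R+1)^2/8}$, which gives the last claim.
\end{proof}

\subsection{The core resolvent estimate and the tube branch}
Let $\Lambda f=v^G\cdot\nabla f+v^f\cdot\nabla G$. Decompose $Y$
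orthogonally as $Y_1\oplus Y_{\rm rad}\oplus Y_\perp$, where $Y_1$ is
spanned by $G,\partial_1G,\partial_2G$, and $Y_{\rm rad}$ consists of the
radial functions of zero mass. We use the following known facts.
\begin{itemize}
\item The operator $L_0$ is self-adjoint in $Y$, with
$-\langle L_0f,f\rangle_Y=\|\nabla f\|_Y^2-\|f\|_Y^2\ge0$, and $L_0\le-1$
on $Y_1^\perp$. The operator $\Lambda$ is skew-symmetric \cite{GWglobal}.
Its kernel is $Y_1\oplus Y_{\rm rad}$ \cite{M3}. Both operators preserve
the three subspaces.
\item For large $\alpha$ and all $\mu\in\R$,
$\|(i\mu-L_0+\alpha\Lambda)^{-1}\|_{Y_\perp\to Y_\perp}\le C\alpha^{-1/3}$
\cite{LWZ}.
\item There is a smooth function $w_\infty$, of the form
$\phi(r)\sin2\theta$, with $\Lambda w_\infty=\cM G$
\cite[Proposition~3.1]{GW}. The formula for $w_\infty$ in that proof shows
that $|\nabla^kw_\infty|\le Ce^{-r^2/5}$ for $k\le2$.
\end{itemize}
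The resolvent bound extends to the half-plane $\Rea z\ge-\frac12$. This
follows by perturbation for $|\Rea z|\le c\alpha^{1/3}$, and by
dissipativity for larger $\Rea z$. The first fact also gives
\begin{equation}\label{eq:coercive}
\Rea\langle(z-L_0+\alpha\Lambda)f,f\rangle_Y\ge\tfrac14\|\nabla f\|_Y^2,
\qquad f\in Y_1^\perp,\quad\Rea z\ge-\tfrac12 .
\end{equation}

\begin{lemma}[Core estimate]\label{lem:core}
Let $\alpha$ be large, $\Rea z\ge-\frac12$, $\diver b=0$ and
$\|b\|_\infty+\|\nabla\varphi\|_Y\le R$. Suppose that $g$ is smooth,
supported in $r\le R+1$, and
\[
(z-L_0+\alpha\Lambda)g=\lambda\cM g-b\cdot\nabla g-v^g\cdot\nabla\varphi+F.
\]
Then $\|\nabla g\|_Y\le C\|F\|_Y+CR\|g_1\|_Y$, where $g_1$ is the component
of $g$ in $Y_1$.
\end{lemma}

\begin{proof}
Put $\mathcal Dh=\lambda\one_{\{r\le R+1\}}\cM h-b\cdot\nabla h
-v^h\cdot\nabla\varphi$. Then $\|\mathcal Dh\|_Y\le CR\|\nabla h\|_Y$. If
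$h$ is radial, each term of $\mathcal Dh$ has zero mean on circles. Indeed,
$\cM h$ is a multiple of $\cos2\theta$, the flux of $b$ through circles
vanishes, and $v^h\cdot\nabla$ is a radial multiple of $\partial_\theta$.

Project the equation on $Y_\perp$. By \eqref{eq:coercive} and the resolvent
bound,
\[
\|\nabla g_\perp\|_Y^2\le4\|\mathcal Dg+F\|_Y\|g_\perp\|_Y
\le C\alpha^{-1/3}\|\mathcal Dg+F\|_Y^2 .
\]
In the projection on $Y_{\rm rad}$, the term $\mathcal Dg_{\rm rad}$ drops
out. So \eqref{eq:coercive} gives
\[
\|\nabla g_{\rm rad}\|_Y\le CR(\|\nabla g_\perp\|_Y+\|g_1\|_Y)+C\|F\|_Y .
\]
Combining the two estimates,
\[
\|\nabla g\|_Y\le CR^2\alpha^{-1/6}\|\nabla g\|_Y
+C(1+R\alpha^{-1/6})\|F\|_Y+CR\|g_1\|_Y .
\]
Since $R^2\alpha^{-1/6}\to0$, the lemma follows.
\end{proof}

\begin{proposition}[A priori bound and spectral stability]\label{prop:tube}
There is an absolute constant $K_0$ such that \eqref{eq:HK} implies
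$\|w\|_{H^1(4)}\le K_0$ and \eqref{S}.
\end{proposition}

\begin{proof}
Let $\chi$ be a radial cutoff, equal to $1$ for $r\le R$, supported in
$r\le R+1$, and bounded in $C^2$.

\medskip\noindent\textit{1. The profile.}
By \eqref{eq:steady}, the function $f=w-\lambda w_\infty$ satisfies
\[
(-L_0+\alpha\Lambda)f=\lambda\cM f-v^w\cdot\nabla f
-v^f\cdot\nabla(\lambda w_\infty)+F_0,
\]
where $F_0=\lambda L_\lambda w_\infty
-\lambda^2v^{w_\infty}\cdot\nabla w_\infty$ and $\|F_0\|_Y\le C$. Hence
$g=\chi f$ satisfies the equation of Lemma~\ref{lem:core} with $z=0$,
$b=v^w$ and $\varphi=\lambda w_\infty$. The source $F$ is $\chi F_0$ plus
two kinds of commutator terms.

The local commutators are supported in $R\le r\le R+1$, and are bounded by
$C_KR(|f|+|\nabla f|)$. The nonlocal commutator is
\[
\bigl((1-\chi)v^g-\chi v^{(1-\chi)f}\bigr)\cdot
\nabla(\alpha G+\lambda w_\infty).
\]
Both are $O(\alpha^{-\infty})$ in $Y$, by Lemma~\ref{lem:local},
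\eqref{eq:BS2}, the bound $\|v^g\|_\infty\le C_K$, and the decay of $G$ and
$w_\infty$. Since $f$ has zero mass and zero first moments,
$\|g_1\|_Y=O(\alpha^{-\infty})$ as well.

For $\alpha\ge\alpha_0(K)$ we conclude that $\|\nabla g\|_Y\le C$, and so
$\|\nabla(\chi w)\|_Y\le C$. Together with Lemma~\ref{lem:local}, this
gives $\|w\|_{H^1(4)}\le K_0$.

\medskip\noindent\textit{2. The spectrum.}
Suppose that \eqref{S} fails, and normalize the eigenfunction by
$\|f\|_1+\|f\|_4=1$. Then
\[
(z-L_0+\alpha\Lambda)f=\lambda\cM f-v^w\cdot\nabla f-v^f\cdot\nabla w .
\]
Apply Lemma~\ref{lem:core} to $g=\chi f$, with $b=v^w$ and
$\varphi=\chi w$. Besides local commutators as above, the source consists
of
\[
\alpha\bigl((1-\chi)v^g-\chi v^{(1-\chi)f}\bigr)\cdot\nabla G
+w\,v^g\cdot\nabla\chi-v^{(1-\chi)f}\cdot\chi\nabla w .
\]
By Lemma~\ref{lem:local} and the first part, $F$ and $g_1$ are
$O(\alpha^{-\infty})$ in $Y$. Thus $\|\nabla g\|_Y=O(\alpha^{-\infty})$.
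Adding the tail of $f$, we get $\|f\|_1+\|f\|_4=O(\alpha^{-\infty})$. This
contradicts the normalization for large $\alpha$.
\end{proof}

\begin{proposition}[Tubes]\label{prop:tubeexist}
There are absolute constants $K,C_1$ such that
Theorem~\ref{thm:main}\textup{(ii)} holds. The vortex $\omega^{\rm tube}$
satisfies \eqref{S} and is continuous in $\lambda$.
\end{proposition}

\begin{proof}
Take $K=K_0+1$ and $C_1=\max(c_*^{-1},\alpha_0(K)/\log2)$. Fix $\lambda_1$
and $\alpha\ge C_1\log\frac2{1-\lambda_1}$. Consider the pairs
$(\lambda,\omega)$ where $\lambda\in[0,\lambda_1]$ and $\omega$ is a vortex
of circulation $\alpha$ with $\|\omega-\alpha G\|_{H^1(4)}\le K$. By
Lemma~\ref{lem:degree} they form a compact set. By
Proposition~\ref{prop:tube}, each such vortex is regular and satisfies the
strict inequality. The projection of this set to $[0,\lambda_1]$ is
therefore a finite covering. Its fibre over $\lambda=0$ is $\{\alpha G\}$,
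so every fibre consists of one point.
\end{proof}

\subsection{Weak asymmetry at bounded circulation}

\begin{proposition}\label{prop:weak}
There is $\lambda_*\in(0,\frac12]$ such that every vortex with
$\lambda\le\lambda_*$ and $|\alpha|\le C_1\log4$ satisfies \eqref{S}.
\end{proposition}

\begin{proof}
Otherwise there are vortices $\omega_n$, with $\lambda_n\to0$ and
$\alpha_n\to\alpha$, that have eigenfunctions $f_n\in\mathcal S_{00}$ with
$\Rea z_n\ge-\frac12$. Normalize $\|f_n\|_1+\|f_n\|_4=1$. By
Lemma~\ref{lem:degree} and uniqueness at $\lambda=0$, we have
$\omega_n\to\alpha G$ in $H^1(8)$. Estimate \eqref{eq:absorb} with $m=8$
and $\sigma=1$ gives
\[
\|f_n\|_{H^1(8)}^2\le C\int|f_n|^2\jx^{15}+C\|f_n\|_{L^2(8)} .
\]
Since $\|f_n\|_2\le1$, the sequence is bounded in $H^1(8)$. A subsequence
converges in $L^1\cap L^4$ to some $f\ne0$. Testing the equation against a
test function that is not orthogonal to $f$ shows that $z_n$ is bounded. So
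$L_0-\alpha\Lambda$ has an eigenvalue with $\Rea z\ge-\frac12$ in
$L^2_{00}(8)$. But its spectrum in $L^2_{00}(m)$, $m>3$, lies in
$\Rea z\le-1$ \cite{GWglobal}; see also \cite[Section~2.1]{GMreview}.
\end{proof}

Existence in Theorem~\ref{thm:main}(iii) follows from
Lemma~\ref{lem:degree}, since the degree is nonzero.

\section{The three-dimensional linear and nonlinear stability}
\label{sec:3D}

This section shows that \eqref{S} implies \eqref{eq:decay} for any
$(\lambda,\alpha)$. Constants may now depend on $\omega$, $\lambda$ and
$m$. We write $\|\cdot\|$ for the norm of $\X(m)$, and
\[
\|F\|_{(p)}=\sup_{x_3}\|\jx^mF(\cdot,x_3)\|_{L^p(\R^2)} .
\]

\subsection{The short-time theory}
We recall the kernel estimates of \cite{GWlow,GM3D} and
\cite[Section~3.3]{JT}. They hold for every $\lambda\in[0,1)$ and $m>1$.

At axial distance $s$, the three-dimensional Biot--Savart kernel
$\mathcal K(\cdot,s)$ is bounded by $C(r^2+s^2)^{-1}$. Its norms in
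$L^{4/3}(\R^2)$ and $L^4(\R^2)$ are $O(|s|^{-1/2})$ and $O(|s|^{-3/2})$.
Young's inequality gives
\begin{equation}\label{eq:BS3}
\|\mathcal K(\cdot,s)*f\|_4\le C\min(|s|^{-1/2},|s|^{-3/2})\|f\|_{L^2(m)} .
\end{equation}
Hence $\sup_{x_3}\|v\|_{L^4(\R^2)}\le C\|\eta\|$, and
\[
\|\overline U\times\eta+v\times\overline\Omega\|_{(2)}\le C\|\eta\|,\qquad
\|v\times\eta'\|_{(4/3)}\le C\|\eta\|\|\eta'\| .
\]
The operator $T(t)$ is a Gaussian convolution composed with diagonal linear
maps. It preserves $\Y(m)$, and $T(t)\curl$ takes values in $\Y(m)$. For
$0<t\le1$ and $p\in\{\frac43,2\}$,
\[
\|T(t)F\|_{(2)}+\sqrt t\,\|\nabla T(t)F\|_{(2)}\le C\|F\|_{(2)},\qquad
\|T(t)\curl F\|\le Ct^{-1/p}\|F\|_{(p)} .
\]

These singularities are integrable. Picard iteration and the singular
Gronwall inequality therefore give uniqueness of mild solutions and a
semigroup $S(t)$ on $\Y(m)$ for the linearized equation. For small
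$\eta_0$ they also give a mild solution on $[0,1]$ with
\begin{equation}\label{eq:timeone}
\|\eta(t)-S(t)\eta_0\|\le C\|\eta_0\|^2,\qquad0\le t\le1 .
\end{equation}
For divergence-free $\eta$, the linear term
$\curl(\overline U\times\eta+v\times\overline\Omega)$ is bounded in
$\|\cdot\|_{(2)}$ by $C(\|\eta\|+\|\nabla\eta\|_{(2)})$. Iteration in the
norm $\sup_t(\|\eta\|+\sqrt t\,\|\nabla\eta\|_{(2)})$ then gives
\[
\|\nabla S(t)\eta_0\|_{(2)}\le Ct^{-1/2}\|\eta_0\|,\qquad0<t\le1 .
\]

\subsection{The linear decay}

\begin{proposition}\label{prop:linear}
If \eqref{S} holds and $m>m_\lambda$, then $\|S(t)\|\le Ce^{-\nu t}$.
\end{proposition}

\begin{proof}
For divergence-free fields the linearized equation is
\begin{gather*}
\partial_t\eta=\bigl(\diag(\cH,\cA)+\partial_3^2-x_3\partial_3\bigr)\eta
+\cR\eta,\\
\cR\eta=\omega\,\partial_3v-\bigl((v_h-v^{\eta_3})\cdot\nabla\omega\bigr)e_3,
\end{gather*}
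where $v_h=(v_1,v_2)$. Since $\diver v=0$, the third component of $\cR\eta$
has zero horizontal integral. Let $S_0(t)$ be the product of
$\diag(e^{t\cH},e^{t\cA})$ with the axial Ornstein--Uhlenbeck semigroup.
The latter is an averaging operator, so Proposition~\ref{prop:planar} gives
$\|S_0(t)\|\le Ce^{-\nu t}$ on $\X(m)$. Moreover,
\begin{equation}\label{eq:duhamel}
S(t)\eta_0=S_0(t)\eta_0+\int_0^tS_0(t-s)\cR S(s)\eta_0\,ds ,
\end{equation}
because both sides solve the same Volterra equation with kernel $T$.

The field $v_h-v^{\eta_3}$ is the horizontal part of
\[
\int\mathcal K(\cdot,s)*\bigl(\eta(\cdot,x_3-s)-\eta(\cdot,x_3)\bigr)\,ds .
\]
The difference in the integrand has $L^2(m)$ norm at most
$C|s|^{1/3}\|\eta\|^{2/3}\|\partial_3\eta\|^{1/3}$. By \eqref{eq:BS3},
\begin{equation}\label{eq:R}
\|\cR\eta\|\le C\|\partial_3\eta\|
+C\|\eta\|^{2/3}\|\partial_3\eta\|^{1/3}.
\end{equation}
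If $\tau_h$ denotes axial translation, then
$\tau_hS(t)=S(t)\tau_{e^{-t}h}$. Taking difference quotients and using the
smoothing at time one, we get
\[
\|\partial_3S(t)\|\le Ce^{-t}\|S(t-1)\|,\qquad t\ge1 .
\]

Suppose that $\|S(t)\|\le Ce^{\beta t}$, which is true for some $\beta$.
Then \eqref{eq:R} gives
$\|\cR S(t)\|\le C(1+t^{-1/2})e^{(\beta-1/3)t}$. By \eqref{eq:duhamel}, we
may replace $\beta$ by $\max(-\nu,\beta-\frac14)$. After finitely many
steps we reach $\beta=-\nu$.
\end{proof}

\subsection{The nonlinear decay}
Let $b_n=e^{\nu n}\|\eta(n)\|$. As long as the solution is small,
\eqref{eq:timeone} and Proposition~\ref{prop:linear} give
\[
b_n\le C'\|\eta_0\|+C'\sum_{k<n}e^{-\nu k}b_k^2 .
\]
If $\|\eta_0\|$ is small enough, induction yields $b_n\le2C'\|\eta_0\|$ for
all $n$. The solution is then global, and \eqref{eq:timeone} covers the
intermediate times. Together with Propositions~\ref{prop:layer},
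\ref{prop:tubeexist} and~\ref{prop:weak}, this proves \eqref{eq:decay}.

\section{The sharpness of the estimates and the failure of uniqueness}
\label{sec:sharp}

This section completes the proof of Theorem~\ref{thm:main} and proves
Theorem~\ref{thm:three} and Proposition~\ref{prop:scales}.

\subsection{The rate and the weight}\label{sec:rate}
Suppose that $\|\eta(t)\|\le\phi(t)\|\eta_0\|$ for all small data. Scaling
the data to zero in \eqref{eq:timeone} gives $\|S(t)\|\le\phi(t)$. For
$f\in L^2_0(m)$ independent of $x_3$ we have $S(t)(fe_3)=(e^{t\cA}f)e_3$.
Hence
\begin{equation}\label{eq:lower}
\|e^{t\cA}\|_{L^2_0(m)\to L^2_0(m)}\le\phi(t).
\end{equation}
The eigenvalue $-\nu$ found in the proof of Proposition~\ref{prop:planar}
now excludes every exponent larger than $\nu$.

Next let $f_n(x)=f((x-n^2e_2)/n)$, where $0\ne f\in C_c^\infty$ has zero
mass. After normalization in $L^2(m)$, these functions tend weakly to zero.
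The formula for $e^{tL_\lambda}$ gives
\[
\frac{\|e^{tL_\lambda}f_n\|_{L^2(m)}}{\|f_n\|_{L^2(m)}}
\longrightarrow e^t\,e^{-t/2}\,e^{-m\nu t}=e^{\beta_mt}.
\]
Since $e^{t\cA}-e^{tL_\lambda}$ is compact, $\phi(t)\ge e^{\beta_mt}$. For
$m<m_\lambda$ we have $\beta_m>-\nu$. This completes the proof of
Theorem~\ref{thm:main}.\qed

\subsection{Proof of Theorem~\ref{thm:three}}
For $\lambda$ close to $1$, the range \eqref{eq:overlap} is nonempty and
consists of large $|\alpha|$. In this range
\[
\|\omega^{\rm layer}\|_2\le\frac{|\alpha|}{\sqrt{32\pi}}
<\frac{|\alpha|}{\sqrt{8\pi}}-K\le\|\omega^{\rm tube}\|_2 ,
\]
so the two vortices are distinct. Both are regular. If every vortex with
these parameters were regular, Lemma~\ref{lem:degree} would show that there
are finitely many, each of index $1$, with total index $1$. This is
impossible. Hence there is a third vortex, which is not regular. For it,
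\eqref{eq:lower} forces $\phi(t)\ge1$.

Suppose that a continuous selection of vortices exists. By compactness it
is continuous in $Z$ on compact sets of parameters. Fix $\lambda_1$ close
to $1$ and $\alpha_1$ in the range \eqref{eq:overlap}. On the segment from
$(\lambda_1,0)$ to $(\lambda_1,\alpha_1)$, the selection and
$\omega^{\rm layer}$ agree at the initial point, where the vortex is
unique. The set where they agree is closed, and it is open by local
uniqueness. So they agree at $(\lambda_1,\alpha_1)$. The same argument on
the segment from $(0,\alpha_1)$ to $(\lambda_1,\alpha_1)$ identifies the
selection with $\omega^{\rm tube}$. This is a contradiction.\qed

\subsection{Proof of Proposition~\ref{prop:scales}}
We may assume $\alpha>0$, so that $\omega>0$. We use
$\int\omega\,P^*\varphi=0$ for smooth $\varphi$ whose derivatives grow at
most polynomially.

\medskip\noindent\textit{1. The layer scale.}
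Put
\[
Q=\iint\frac{(x_1-y_1)^2-(x_2-y_2)^2}{|x-y|^2}\,\omega(x)\omega(y)\,dx\,dy .
\]
Choose $\varphi=\frac1{2\pi}\log|\cdot|*\omega$, then $\varphi=x_1x_2$, and
then $\varphi=r^2$. After symmetrizing the double integrals, we obtain
\[
\|\omega\|_2^2=\frac{\alpha^2+\lambda Q}{8\pi},\qquad
Q=4\pi\int x_1x_2\,\omega,\qquad\int(Ax\cdot x)\,\omega=2\alpha .
\]
Since $|x_1x_2|\le(Ax\cdot x)/\sqrt{1-\lambda^2}$, estimate
\eqref{eq:enstrophy} follows.

\medskip\noindent\textit{2. The tube scale.}
Let $\alpha\ge1$ and $\|\omega-\alpha G\|_{H^1(4)}\le K'$, and let
constants depend on $K'$. Estimate \eqref{eq:vw} holds with $K'$, and
$\int r^2\omega\le C\alpha$. So there is $R_0$, depending only on $K'$,
such that the disc $r\le R_0$ carries half of the mass and
\[
Pe^{-r^2}\ge(2r^2-C)e^{-r^2}\ge0\qquad\text{for }r\ge R_0 .
\]
Harnack's inequality along $O(\alpha)$ balls of radius $1/\alpha$ gives
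$\omega\ge e^{-C\alpha}$ for $r\le R_0+1$. Lemma~\ref{lem:kato}(b), applied
to $(e^{-C\alpha-r^2}-\omega)_+$, then gives
$\omega\ge e^{-C\alpha-r^2}$ everywhere.

Let $\xi=x_2^2-\frac12x_1^2$. We have
$|\alpha v^G\cdot\nabla\xi|\le3\gamma|x_1|/r$ and $a_1\ge\frac12$, so
\[
P^*\xi=1+a_1x_1^2-2\nu x_2^2+u\cdot\nabla\xi
\ge1-2\nu x_2^2-C'\alpha^2r^{-2}.
\]
Let $F$ be the smooth convex function with $F=0$ for $\xi\le0$ and
$F'(\xi)=e^{-C'\alpha^2/\xi}$ for $\xi>0$. Since $r^2\ge\xi$ and
$|\nabla\xi|^2\ge4\xi$,
\[
P^*F(\xi)=F'(\xi)P^*\xi+F''(\xi)|\nabla\xi|^2\ge F'(\xi)-2\nu x_2^2 .
\]
Therefore $\int F'(\xi)\,\omega\le C\nu\alpha$. On the unit disc centred at
$(0,\sqrt\alpha+2)$ we have $\xi\ge\alpha$ and $r^2\le16\alpha$. The
integral is thus at least $e^{-C\alpha}$. Hence $\nu\ge e^{-C\alpha}$,
which is the claim.\qed

\begin{thebibliography}{99}

\bibitem{Bu} J. M. Burgers, \emph{A mathematical model illustrating the
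theory of turbulence}, Adv. Appl. Mech. 1 (1948), 171--199.

\bibitem{EN} K.-J. Engel and R. Nagel, \emph{One-Parameter Semigroups for
Linear Evolution Equations}, Springer, 2000.

\bibitem{GM3D} Th. Gallay and Y. Maekawa, \emph{Three-dimensional stability
of Burgers vortices}, Comm. Math. Phys. 302 (2011), 477--511.

\bibitem{GMreview} Th. Gallay and Y. Maekawa, \emph{Existence and stability
of viscous vortices}, in Handbook of Mathematical Analysis in Mechanics of
Viscous Fluids, Springer, 2018; arXiv:1610.08384.

\bibitem{GWglobal} Th. Gallay and C. E. Wayne, \emph{Global stability of
vortex solutions of the two-dimensional Navier--Stokes equation}, Comm.
Math. Phys. 255 (2005), 97--129.

\bibitem{GWlow} Th. Gallay and C. E. Wayne, \emph{Three-dimensional
stability of Burgers vortices: the low Reynolds number case}, Physica D 213
(2006), 164--180.

\bibitem{GW} Th. Gallay and C. E. Wayne, \emph{Existence and stability of
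asymmetric Burgers vortices}, J. Math. Fluid Mech. 9 (2007), 243--261.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial
Differential Equations of Second Order}, Springer, 2001.

\bibitem{JT} J. Jia and T. Tao, \emph{Three-dimensional stability of weakly
asymmetric Burgers vortices: a circulation-independent asymmetry threshold
and optimal decay}, arXiv preprint, November 2026.

\bibitem{Kh} R. Khasminskii, \emph{Stochastic Stability of Differential
Equations}, 2nd ed., Springer, 2012.

\bibitem{LWZ} T. Li, D. Wei and Z. Zhang, \emph{Pseudospectral and spectral
bounds for the Oseen vortices operator}, Ann. Sci. \'Ec. Norm. Sup\'er. 53
(2020), 993--1035; arXiv:1701.06269.

\bibitem{LC} S. J. Lin and G. M. Corcos, \emph{The mixing layer:
deterministic models of a turbulent flow. Part 3}, J. Fluid Mech. 141
(1984), 139--178.

\bibitem{M1} Y. Maekawa, \emph{On the existence of Burgers vortices for
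high Reynolds numbers}, J. Math. Anal. Appl. 349 (2009), 181--200.

\bibitem{M2} Y. Maekawa, \emph{Existence of asymmetric Burgers vortices and
their asymptotic behavior at large circulations}, Math. Models Methods
Appl. Sci. 19 (2009), 669--705.

\bibitem{M3} Y. Maekawa, \emph{Spectral properties of the linearization at
the Burgers vortex in the high rotation limit}, J. Math. Fluid Mech. 13
(2011), 515--532.

\bibitem{MKO} H. K. Moffatt, S. Kida and K. Ohkitani, \emph{Stretched
vortices -- the sinews of turbulence; large-Reynolds-number asymptotics},
J. Fluid Mech. 259 (1994), 241--264.

\bibitem{Neu} J. C. Neu, \emph{The dynamics of stretched vortices},
J. Fluid Mech. 143 (1984), 253--276.

\bibitem{PP} A. Prochazka and D. I. Pullin, \emph{Structure and stability
of non-symmetric Burgers vortices}, J. Fluid Mech. 363 (1998), 199--228.

\bibitem{RS} A. C. Robinson and P. G. Saffman, \emph{Stability and
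structure of stretched vortices}, Stud. Appl. Math. 70 (1984), 163--181.

\bibitem{Sal} Salkimbayev, preprint, 2026, as cited in \cite{JT}.

\end{thebibliography}
\end{document}
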